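# The Sierpiński carpet does not attain its conformal dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard Sierpiński carpet is not quasisymmetric to a Loewner space and does not attain its Ahlfors regular conformal dimension. We also prove that no time change and quasisymmetric change of metric makes Brownian motion on a planar Barlow–Bass carpet satisfy the classical parabolic Harnack inequality. The same argument gives hyperbolic Coxeter groups whose boundaries have the combinatorial Loewner property but are not quasisymmetric to Loewner spaces. This disproves Kleiner's conjecture for group boundaries.

## 1. Introduction

Barlow and Bass [BB93, BB99] used reflection symmetries to prove Harnack inequalities and anomalous heat kernel bounds on Sierpiński carpets. They had to abandon the usual analytic route, in which Sobolev inequalities are read off from the geometry. One may ask whether this difficulty is intrinsic, or whether classical analysis returns after a better choice of metric and measure. We show that, in the plane, it is intrinsic.

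A metric $\theta$ on $K\subset\mathbb C$ is *quasisymmetric* if
$$\frac{\theta(x,y)}{\theta(x,z)}\le\eta\Big(\frac{|x-y|}{|x-z|}\Big)$$
for some homeomorphism $\eta$ of $[0,\infty)$. The *(Ahlfors regular) conformal dimension* of $K$ is the infimum of those $Q$ for which some quasisymmetric metric is Ahlfors $Q$-regular.

A space $(K,\theta,\mu)$ supports a *$p$-Poincaré inequality* if, for all Lipschitz $f$ and all $\theta$-balls $B$ of radius $s$,
$$\frac1{\mu(B)}\int_B|f-f_B|\,d\mu\le Cs\Big(\frac1{\mu(CB)}\int_{CB}(\operatorname{Lip}f)^p\,d\mu\Big)^{1/p}.$$
Here $\operatorname{Lip}f$ is the pointwise Lipschitz constant. For complete doubling spaces this agrees with the upper gradient definition [Ke]. A *Loewner space* is a compact $Q$-regular space, $Q>1$, that supports a $Q$-Poincaré inequality [HK].

Divide the unit square into $\ell^2$ equal squares, $\ell\ge3$. Keep a proper subfamily that contains all squares touching the boundary and is symmetric in both midlines, and iterate. If the limit set is connected, we call it a *square carpet*. This class contains the standard carpet and all the planar carpets of [BB93, BB99, BBKT], other than the full square.

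**Theorem A.** *No square carpet is quasisymmetric to a Loewner space. The standard Sierpiński carpet does not attain its conformal dimension.*

**Theorem B.** *Let $K\ne[0,1]^2$ be a planar generalized Sierpiński carpet in the sense of [BBKT]. There is no quasisymmetric metric $\theta$ and smooth measure $\mu$ of full quasi-support such that Brownian motion on $K$, time-changed by $\mu$, satisfies the parabolic Harnack inequality $\mathrm{PHI}(2)$ with respect to $\theta$. That is, the conformal walk dimension is not attained.*

**Theorem C.** *For $q\ge7$ let $W_q=[4,3,q]$ be the Coxeter group on four generators with $m_{12}=4$, $m_{23}=3$, $m_{34}=q$, and all other pairs commuting. Then $W_q$ is hyperbolic, and its boundary has the combinatorial Loewner property (CLP). This boundary is not quasisymmetric to a Loewner space and does not attain its conformal dimension.*

### Previous results

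Theorem A settles the attainment problem for the carpet [BK, Problem 6.2]. Keith and Laakso [KL] showed that the Euclidean metric is not optimal, and Kwapisz [Kw] gave rigorous numerical bounds for the conformal dimension. Bourdon and Kleiner [BoK1] proved that the carpet has the CLP. Murugan and Shimizu [MS] showed that an optimal measure would have to be comparable to a $p$-energy measure, and Murugan [Mu] extended this to all generalized carpets. Anttila and Eriksson-Bique [AE2] proved non-attainment for products of two or more copies of the carpet, and they list the carpet itself as open.

Kajino and Murugan [KM] proved that $\mathrm{PHI}(2+\varepsilon)$ can always be achieved, and asked when $\mathrm{PHI}(2)$ can be [KM, Problem 1.3]. It can on the planar gasket [Ki], but not on the Vicsek set or the higher-dimensional gaskets [KM]. For carpets they reduced the question to energy measures of harmonic functions. Theorem B answers it in the plane.

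Kleiner [Kl, Conjecture 7.5] conjectured that approximately self-similar CLP spaces are quasisymmetric to Loewner spaces. Group boundaries were the intended application [BoK1]. The known counterexamples are Laakso-type spaces [AE1] and products [AE2]. Non-Loewner group boundaries are known [BP, BoK2], but those also fail the CLP. To my knowledge, Theorem C gives the first counterexamples among group boundaries.

### Outline

Suppose a Poincaré inequality holds in a suitable metric. The differentiable structure is then one-dimensional, which lets us make the $p$-energy exactly invariant under local symmetries (§3). Blowing up gives a $p$-harmonic function whose gradient has size comparable to one (§4). Differences of such functions solve linear uniformly elliptic equations, and a flux estimate shows that no such function is constant on a segment (§5).

Finally we zoom in where two mirrors cross, and compare the function with its reflection (§6). The limit cannot be odd, since it would vanish on a mirror. This forces a saddle at infinitely many crossings, which polynomial growth forbids.

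The last step uses planarity. We do not treat the Menger sponge or carpets in $\mathbb R^d$, $d\ge3$.

## 2. The general theorem

Write $\mathbb D(x,r)$ for open discs, $\mathbb D=\mathbb D(0,1)$, $\sigma(z)=-\bar z$ and $\tau(z)=\bar z$. We also write $\lambda$ for the map $z\mapsto\lambda z$. Möbius maps may reverse orientation.

Let $G$ be a countable group of Möbius maps containing $\sigma$, $\tau$ and some dilation $\lambda>1$. Call $\phi\in G$ a *local symmetry from $Y$ to $Y'$* on an open set $N\subset\mathbb C$ if $\infty\notin\phi(N)$ and $\phi(Y\cap N)=Y'\cap\phi(N)$.

**Definition 2.1.** A continuum $K\subset\mathbb C$ has *crossing mirrors* if there are such a group $G$, a closed set $X\subset\mathbb C$ and $c>0$ with the following properties.

- **(M1)** $X$ is locally connected, contains both coordinate axes, and is invariant under $\sigma,\tau,\lambda^{\pm1}$. The set $X\setminus\{0\}$ is connected.
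- **(M2)** For $x\in K$ and $0<r\le1$ there is a local symmetry $\phi$ from $X$ to $K$ on $\mathbb D$ with $\phi(\mathbb D)\subset\mathbb D(x,r)$ and $|\phi'(0)|\ge cr$.
- **(M3)** For $x\in[-1,1]$ and $0<r\le1$ there is a local symmetry $\phi\in PSL_2(\mathbb R)$ from $X$ to $X$ on $\mathbb D$ with $\phi(\mathbb D)\subset\mathbb D(x,r)$ and $|\phi'(0)|\ge cr$.

Fix parameters
$$1<p\le2,\qquad \kappa\ge0,\qquad (p,\kappa)\ne(2,0).$$
Let $Y$ denote $K$ or $X$. Unless stated otherwise, balls are Euclidean: $B(x,r)=Y\cap\mathbb D(x,r)$ with $x\in Y$. A *gauge* on $Y$ is a quasisymmetric metric $\theta$ together with a Radon measure $\mu$ such that
$$\mu(B)\asymp r^{-\kappa}\delta(B)^p,\qquad \delta(B):=\operatorname{diam}_\theta B, \tag{2.1}$$
for all balls $B$ of radius $r\le\operatorname{diam}Y$. For $\kappa=0$ this is Ahlfors $p$-regularity.

**Theorem 2.2.** *Let $K$ have crossing mirrors. If $\kappa>0$, assume that $G$ consists of similarities. Then no gauge on $K$ supports a $p$-Poincaré inequality.*

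Under these hypotheses $|\phi'|^\kappa$ is a constant for each $\phi\in G$.

We use standard facts about quasisymmetric metrics on connected sets [He, Chapters 10–11]. For each gauge there is $\alpha\in(0,1]$ such that
$$\theta(x,y)\asymp\delta(B(x,|x-y|)),\qquad (r'/r)^{1/\alpha}\lesssim\frac{\delta(B')}{\delta(B)}\lesssim(r'/r)^\alpha \tag{2.2}$$
whenever $B=B(x,r)$, $B'=B(x',r')$ and $r'+|x-x'|\lesssim r$. A ball for either metric lies between two concentric balls of comparable radii for the other. Also $\operatorname{dist}_\theta(B,Y\setminus\frac32B)\gtrsim\delta(B)$. Hence $\mu$ is doubling for both metrics. The sum of two gauges is a gauge.

Put
$$\mathcal R(B)=\delta(B)^2/\mu(B)\asymp r^\kappa\delta(B)^{2-p}.$$
For $B,B'$ as above,
$$\mathcal R(B')\lesssim(r'/r)^\beta\,\mathcal R(B),\qquad\beta=\kappa+(2-p)\alpha>0. \tag{2.3}$$

For a Radon measure $\nu$ define
$$P_\nu(x,r)=\int_0^r\big(t^\kappa\nu(B(x,t))\big)^{1/p}\,\frac{dt}t .$$
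For a gauge, (2.1) and (2.2) give
$$P_\mu(x,r)\asymp\delta(B(x,r)). \tag{2.4}$$
We say that $\nu$ *controls $f$ at $(x,y)$ with constant $A$* if
$$|f(x)-f(y)|\le A\big(P_\nu(x,A|x-y|)+P_\nu(y,A|x-y|)\big).$$
It controls $f$ *locally* with constant $A$ if each point has a neighbourhood in which this holds for all pairs. We write $\phi^*\nu(E)=\nu(\phi E)$.

**In §§3–6 we assume, for a contradiction, that a gauge $(\theta_0,\mu_0)$ on $K$ supports a $p$-Poincaré inequality.**

## 3. An invariant energy

**Proposition 3.1.** *On each of $K$ and $X$ there are a sheaf $\mathcal F$ of algebras of continuous functions, a Radon measure $m$, and a local linear operator $D:\mathcal F(U)\to L^p_{\rm loc}(U,m;\mathbb R)$ with the following properties. Write $\Gamma\langle f\rangle=|Df|^p\,m$.*

- **(E1)** *$\mathcal F$ is stable under composition with piecewise $C^1$ functions. The product and chain rules hold, and $Df=0$ a.e. on each level set of $f$.*
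- **(E2)** *Local symmetries preserve $\mathcal F$, and $\Gamma\langle f\circ\phi\rangle=|\phi'|^\kappa\phi^*\Gamma\langle f\rangle$.*
- **(E3)** *If $f_n\in\mathcal F(U)$ converge locally uniformly to $f$, and $Df_n$ is bounded in $L^p_{\rm loc}$, then $f\in\mathcal F(U)$ and $Df_n\to Df$ weakly in $L^p_{\rm loc}$.*
- **(E4)** *There is $A_0$ such that, for all $f\in\mathcal F(X)$, the measure $\Gamma\langle f\rangle$ controls $f$ at all pairs with constant $A_0$.*
- **(E5)** *If $(\theta,\mu)$ is any gauge on $Y$ and $f$ is $L$-Lipschitz for $\theta$, then $f\in\mathcal F(Y)$ and $\Gamma\langle f\rangle\le CL^p\mu$. The constant $C$ depends on the gauge.*

Self-similar $p$-energies are constructed in [MS] by other means. The construction below, in the spirit of Sullivan's and Tukia's invariant conformal structures, also covers limit sets.

*Proof.* **Step 1: the derivative is a scalar.** Cover $K$ by balls $B_j$ of radius $r$ with bounded overlap. By (2.3),
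$$\sum\delta(B_j)^2=\sum\mathcal R(B_j)\mu_0(B_j)\lesssim r^\beta.$$
So $(K,\theta_0)$ has zero two-dimensional Hausdorff measure.

By Cheeger's theorem [Ch], almost all of $K$ is covered by countably many disjoint Borel sets $U_j$ carrying Lipschitz maps $\chi_j:K\to\mathbb R^{k_j}$, such that every Lipschitz $f$ has a unique differential $df$ with respect to $\chi_j$ a.e. on $U_j$. By [DMR], the image of $\mu_0|_{U_j}$ under $\chi_j$ is absolutely continuous with respect to Lebesgue measure. Hence every chart is one-dimensional.

Set $Df=df\cdot\operatorname{Lip}\chi_j$ on $U_j$. Then $D$ is linear and $|Df|=\operatorname{Lip}f$ a.e.

We use the following standard facts [Ch, HKST]. For Lipschitz $f$, the function $\operatorname{Lip}f$ is the minimal $p$-weak upper gradient. Lipschitz functions are dense in the reflexive Sobolev space $N^{1,p}(K,\theta_0,\mu_0)$. The operator $D$ extends to this space, is local, and obeys the usual calculus rules.

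Put $\mathcal F(U)=C(U)\cap N^{1,p}_{\rm loc}(U)$ and $\Gamma_0\langle f\rangle=|Df|^p\mu_0$. Then (E1) and (E3) hold with the measure $\mu_0$.

**Step 2: $\Gamma_0$ is characterized by control.** We claim:

(a) There is $A$ such that $\Gamma_0\langle f\rangle$ controls $f\in\mathcal F(U)$ at $(x,y)$ with constant $A$ whenever $B(x,2A|x-y|)\Subset U$.

(b) If $\nu$ locally controls $f\in C(U)$ with some constant $A$, then $f\in\mathcal F(U)$ and $\Gamma_0\langle f\rangle\le C(A)\nu$.

For (a), the Poincaré inequality and (2.1) give
$$\frac1{\mu_0(B)}\int_B|f-f_B|\,d\mu_0\lesssim\big(r^\kappa\,\Gamma_0\langle f\rangle(CB)\big)^{1/p}$$
for balls of radius $r$. Sum this along dyadic sequences of balls shrinking to $x$ and to $y$.

For (b), let $B$ be a small ball of radius $r$ and put $B^*=(2A+1)B$. For $t\le2Ar$, Fubini's theorem gives
$$t^\kappa\int_B\nu(B(x,t))\,d\mu_0(x)\le\int_{B^*}t^\kappa\mu_0(B(y,t))\,d\nu(y)\lesssim(t/r)^{\alpha p}\delta(B)^p\nu(B^*).$$
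Minkowski's integral inequality then yields
$$\int_B|f-f_B|^p\,d\mu_0\lesssim\int_BP_\nu(x,2Ar)^p\,d\mu_0(x)\lesssim\delta(B)^p\nu(B^*). \tag{3.1}$$

Now use the usual discrete convolution. Cover $K$ by the $\theta_0$-balls $B_j$ of radius $\varepsilon$ centred at a maximal $\varepsilon$-separated set. Take a $C/\varepsilon$-Lipschitz partition of unity $(\zeta_j)$ subordinate to $(2B_j)$.

Given open sets $V\Subset V'\Subset U$, the functions $f_\varepsilon=\sum f_{B_j}\zeta_j$ tend to $f$ uniformly on $V$. By (3.1) and bounded overlap, for small $\varepsilon$,
$$\int_V(\operatorname{Lip}f_\varepsilon)^p\,d\mu_0\lesssim\varepsilon^{-p}\sum_{B_j\cap V\ne\emptyset}\int_{5B_j}|f-f_{5B_j}|^p\,d\mu_0\lesssim\nu(V').$$
Claim (b) follows from (E3) and regularity of the measures.

**Step 3: symmetrization.** Let $\phi$ be a local symmetry. Near a point $x$ it multiplies distances by a factor between $|\phi'(x)|/2$ and $2|\phi'(x)|$. A change of variable in $P_\nu$ therefore shows:

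(c) If $\nu$ locally controls $f$ with constant $A$, then $|\phi'|^\kappa\phi^*\nu$ locally controls $f\circ\phi$ with constant $4A$.

By (a)–(c), local symmetries of $K$ preserve $\mathcal F$.

For $\phi\in G$ let $U_\phi$ be the set of points of $K$ near which $\phi$ is a local symmetry from $K$ to $K$. Define
$$\Gamma_\phi\langle f\rangle=|\phi'|^\kappa\phi^*\Gamma_0\langle f\circ\phi^{-1}\rangle\quad\text{on }U_\phi,$$
and let it be zero elsewhere. By (a)–(c), $\Gamma_\phi\langle f\rangle\le C\,\Gamma_0\langle f\rangle$, with $C$ independent of $\phi$ and $f$.

The density $N(f)=(d\Gamma_\phi\langle f\rangle/d\mu_0)^{1/p}$ is a.e. homogeneous and subadditive in $f$, and $N(f)\le C|Df|$. So a.e. on $U_j$, for all rational $t$,
$$\big|N(f)-|t|N(\chi_j)\big|\le C|Df-tD\chi_j|.$$
Letting $t\to Df/D\chi_j$ shows that $\Gamma_\phi\langle f\rangle=b_\phi|Df|^p\mu_0$, where $0\le b_\phi\le C$ does not depend on $f$.

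Put $m=(\sup_{\phi\in G} b_\phi)\mu_0$. Since $b_{\rm id}=1$, we have $m\asymp\mu_0$. For every local symmetry $\psi$ of $K$,
$$\Gamma_{\phi\psi}\langle f\circ\psi\rangle=|\psi'|^\kappa\psi^*\Gamma_\phi\langle f\rangle.$$
Taking the supremum over the countable group $G$ gives (E2) on $K$.

**Step 4: transfer to $X$.** Take $\psi$ as in (M2). The maps $\psi_n=\psi\lambda^{-n}$ are local symmetries from $X$ to $K$ on $\mathbb D(0,\lambda^n)$. Use them as charts to define $\mathcal F$ on $X$.

Partition $X$ into a locally finite family of Borel sets $E_n\Subset B(0,\lambda^n)$. On $E_n$ use the derivative $(D(f\circ\psi_n^{-1}))\circ\psi_n$ and the measure $|\psi_n'|^\kappa\psi_n^*m$. Transition maps are local symmetries of $K$, so $\Gamma\langle f\rangle$ can be computed in any chart. Thus (E1)–(E3) hold.

On a given bounded set, the distortion bound used for (c) holds for $\psi_n$ when $n$ is large. So (a) gives (E4). Finally, (2.4) shows that $L^p\mu$ controls every $L$-Lipschitz function, so (b) and (c) give (E5). ∎

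## 4. Good functions

Let $\mathcal F_c(V)$ denote the functions in $\mathcal F$ with compact support in $V$. For $V$ open and relatively compact in the domain of $f$, put
$$e_f(V)=\sup_{\varphi\in\mathcal F_c(V)}\big(\Gamma\langle f\rangle(V)-\Gamma\langle f+\varphi\rangle(V)\big).$$
This is nondecreasing in $V$. Call $h\in\mathcal F(X)$ *harmonic* if $e_h(V)=0$ for all bounded $V$. Equivalently,
$$\int|Dh|^{p-2}Dh\,D\varphi\,dm=0\qquad\text{for all }\varphi\in\mathcal F_c(X). \tag{4.1}$$

**Definition 4.1.** A function $h\in\mathcal F(X)$ is *good* if it is harmonic and $(\theta_h,\Gamma\langle h\rangle)$ is a gauge on $X$ for some metric $\theta_h$.

A good function is nonconstant on every ball. It is $\theta_h$-Lipschitz by (E4) and (2.4). If $h$ is good, so are $h\circ\sigma$, $h\circ\tau$, and $sh+t$ for $s\ne0$.

A *zoom into $Y$* is a sequence of local symmetries $\phi_n$ from $X$ to $Y$ on discs $\mathbb D(0,R_n)$ with $R_n\to\infty$. We normalize functions by
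$$[f]=\frac{f-f(0)}{\operatorname{osc}_{B(0,1)}f}.$$
Convergence of functions will always be locally uniform.

The next two lemmas follow Cheeger's blow-up method [Ch]. Compare the reduction to harmonic functions for $p=2$ in [KM].

**Lemma 4.2.** *Let $(\theta,\mu)$ be a gauge on $Y$, let $f$ be $\theta$-Lipschitz, and let $(\phi_n)$ be a zoom into $Y$. Put $s_n=|\phi_n'(0)|$. Suppose there is $b>0$ such that, for every $R$, the sets $V_n=\phi_n(B(0,R))$ satisfy*
$$|\Gamma\langle f\rangle-b\mu|(V_n)+e_f(V_n)=o\big(\mu(B(\phi_n(0),s_n))\big). \tag{4.2}$$
*Then a subsequence of $[f\circ\phi_n]$ converges to a good function. In particular, this conclusion holds for every good $f$ and every zoom into $X$.*

*Proof.* Put $d_n=\theta(\phi_n(0),\phi_n(1))$ and
$$\theta_n=d_n^{-1}\phi_n^*\theta,\qquad \mu_n=s_n^\kappa d_n^{-p}\phi_n^*\mu,\qquad f_n=d_n^{-1}\big(f\circ\phi_n-f(\phi_n(0))\big).$$
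Since $\phi_n$ has no pole in $\mathbb D(0,R_n)$, the ratio $|\phi_n(x)-\phi_n(y)|/(s_n|x-y|)$ tends to $1$ uniformly on bounded sets. By (2.2),
$$|x-y|^{1/\alpha}\lesssim\theta_n(x,y)\lesssim|x-y|^\alpha$$
on bounded sets. For each fixed ball and all large $n$, the pair $(\theta_n,\mu_n)$ satisfies (2.1), with constants independent of the ball.

Along a subsequence, therefore, $\theta_n\to\theta_\infty$ locally uniformly and $\mu_n\to\mu_\infty$ vaguely, and $(\theta_\infty,\mu_\infty)$ is a gauge on $X$. The $f_n$ are uniformly $\theta_n$-Lipschitz, so we may also assume $f_n\to h$.

By (E2) and (4.2), for every bounded open $V$,
$$|\Gamma\langle f_n\rangle-b\mu_n|(V)\to0,\qquad e_{f_n}(V)\to0.$$
By (E3), $h\in\mathcal F(X)$ and $Df_n\to Dh$ weakly.

Let $\zeta\in\mathcal F_c(X)$ with $0\le\zeta\le1$. Compare $f_n$ with $f_n+\zeta(h-f_n)$, whose derivative is
$$(1-\zeta)Df_n+\zeta Dh+(h-f_n)D\zeta.$$
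The last term tends to zero in $L^p$. Since $e_{f_n}\to0$, convexity gives
$$\limsup_n\int\zeta|Df_n|^p\,dm\le\int\zeta|Dh|^p\,dm.$$
By uniform convexity, $Df_n\to Dh$ strongly in $L^p_{\rm loc}$. Hence $h$ is harmonic and $\Gamma\langle h\rangle=b\mu_\infty$. So $h$ is good, and $[f\circ\phi_n]\to[h]$.

For the last assertion, use the gauge $(\theta_f,\Gamma\langle f\rangle)$ and $b=1$. ∎

**Lemma 4.3.** *A good function exists.*

*Proof.* Let $f$ be a nonconstant $\theta_0$-Lipschitz function on $K$. We first show that
$$e_f(B(x,r))=o(\mu_0(B(x,r)))\quad\text{as }r\to0,\text{ for a.e. }x. \tag{4.3}$$

Otherwise there are $\varepsilon>0$ and a set of positive outer measure on which the upper limit of the ratio exceeds $\varepsilon$. The $5r$-covering lemma then gives finite disjoint families of arbitrarily small balls $B_j$ with
$$e_f(B_j)>\varepsilon\mu_0(B_j),\qquad\sum\mu_0(B_j)\ge c_0,$$
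where $c_0>0$ is fixed.

In each $B_j$ replace $f$ by a competitor that saves energy $\varepsilon\mu_0(B_j)$, truncated to $[\inf_{B_j}f,\sup_{B_j}f]$. As the radii tend to zero, the resulting functions converge uniformly to $f$. Their energies are at most $\Gamma\langle f\rangle(K)-\varepsilon c_0$. This contradicts (E3) and proves (4.3).

The Poincaré inequality shows that $\Gamma\langle f\rangle\ne0$. Choose a point $x$ satisfying (4.3) that is a Lebesgue point of $d\Gamma\langle f\rangle/d\mu_0$ with value $b>0$.

Take $\psi_n$ from (M2) for the disc $\mathbb D(x,r_n)$, and set $\phi_n=\psi_n\lambda^{-n}$. This is a zoom, and $\phi_n(B(0,\lambda^n))\subset B(x,r_n)$. By doubling,
$$\mu_0(B(\phi_n(0),s_n))\ge c_n\,\mu_0(B(x,r_n)),$$
with $c_n>0$ independent of $r_n$. So (4.2) holds if $r_n\to0$ fast enough. ∎

## 5. Differences of good functions

A *difference* is a function $w=u-v$, where $u$ is good and $v$ is good or zero. If $w$ is a difference, so are $-w$ and $w+t$.

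Fix a difference $w$. Let $(\theta,\mu)$ be the sum of the gauges of $u$ and $v$, or the gauge of $u$ if $v=0$. In this section $\delta$ and $\mathcal R$ refer to this gauge, and constants may depend on $u$ and $v$. The function $w$ is $\theta$-Lipschitz, and
$$\mu=J^pm,\qquad J=(|Du|^p+|Dv|^p)^{1/p}.$$

Let $\mathcal L$ be the algebra of $f\in\mathcal F(X)$ such that $|Df|\lesssim J$ a.e. on each bounded set. By (E5) it contains all $\theta$-Lipschitz functions. For $f\in\mathcal L$ put $\nabla f=Df/J$, which is defined $\mu$-a.e.

For real $s\ne t$,
$$\frac{|s|^{p-2}s-|t|^{p-2}t}{s-t}\asymp(|s|+|t|)^{p-2}.$$
Subtracting the equations (4.1) for $u$ and $v$ therefore gives a measurable coefficient $\omega\asymp1$ such that
$$\int\omega\,\nabla w\,\nabla\varphi\,d\mu=0\qquad\text{for all compactly supported }\varphi\in\mathcal L. \tag{5.1}$$

Since $p\le2$, Hölder's inequality and (2.1) give, for a ball $B$ of radius $t$,
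$$\big(t^\kappa\Gamma\langle f\rangle(B)\big)^{1/p}\lesssim\Big(\mathcal R(B)\int_B|\nabla f|^2d\mu\Big)^{1/2}.$$
Insert this in (E4) and use (2.3). With $A=2A_0+1$ we obtain the Morrey inequality
$$(\operatorname{osc}_Bf)^2\lesssim\mathcal R(B)\int_{AB}|\nabla f|^2d\mu\qquad(f\in\mathcal L). \tag{5.2}$$

Each ball $B$ has a $\theta$-Lipschitz *cutoff* $\zeta$, with $0\le\zeta\le1$, equal to $1$ on $B$, compactly supported in $2B$, and satisfying $|\nabla\zeta|\lesssim1/\delta(B)$. Thus $\int|\nabla\zeta|^2d\mu\lesssim1/\mathcal R(B)$.

A *tract* of $w$ is a connected component $\Omega$ of $\{w>t\}$, for any $t\in\mathbb R$. Since $X$ is closed and locally connected, tracts are open in $X$ and path connected. Any two tracts are nested or disjoint.

Put $w_\Omega=(w-t)1_\Omega$. The function $(w-t-\varepsilon)_+1_\Omega$ agrees locally with either $0$ or $(w-t-\varepsilon)_+$. Letting $\varepsilon\to0$ and using (E3), we get $w_\Omega\in\mathcal L$ and $\nabla w_\Omega=1_\Omega\nabla w$.

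For $f=w_\Omega$ or $f=w-t$, testing (5.1) with $\zeta^2f$ gives
$$\int_B|\nabla f|^2d\mu\lesssim\frac{\sup_{2B}f^2}{\mathcal R(B)}. \tag{5.3}$$

**Lemma 5.1.** *Let $w$ be a difference.*

1. *If $w\ge t$ on a loop in $X$, then $w\ge t$ at every point of $X$ about which the loop has nonzero winding number.*
2. *If $w\ge0$ near $x$ and $w(x)=0$, then $w=0$ near $x$.*
3. *There is $N(w)<\infty$ such that every family of pairwise disjoint tracts, at arbitrary levels, has at most $N(w)$ members.*
4. *If $w$ is constant on a nondegenerate compact segment $I\subset X$, then there are arbitrarily small balls $B$ centred on $I$ for which $\operatorname{osc}_Bw/\delta(B)$ is arbitrarily small.*

*Proof.* (1) If a tract $\Omega$ were bounded, testing (5.1) with $w_\Omega$ would give $\nabla w_\Omega=0$. By (5.2), $w_\Omega$ would be constant, which is false. So all tracts of $w$, and likewise of $-w$, are unbounded. A counterexample to (1) would lie in a bounded component of $\{w<t\}$.

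(2) Take $B$ centred at $x$ with $w\ge0$ on $2AB$, and let $\zeta$ be a cutoff for $AB$. Testing with $\zeta^2/(w_++\varepsilon)$ gives
$$\int_{AB}|\nabla\log(w_++\varepsilon)|^2d\mu\lesssim1/\mathcal R(B).$$
By (5.2), the oscillation of $\log(w+\varepsilon)$ on $B$ is bounded independently of $\varepsilon$. Hence $w\le C\varepsilon$ on $B$. Let $\varepsilon\to0$.

(3) This is an argument of Denjoy–Carleman–Ahlfors type. Let $\Omega_1,\dots,\Omega_N$ be disjoint tracts, and put
$$M_j(k)=\max_{X\cap\{|z|\le4^k\}}w_{\Omega_j},\qquad b=4^{1/\alpha}.$$
Each $M_j$ is nondecreasing and eventually positive, and $M_j(k)=O(b^k)$ by (2.2). Call $j$ *slow at $k$* if $0<M_j(k+1)\le b^2M_j(k)$. The growth bound shows that each $j$ is slow on a set of $k$ of lower density at least $1/2$.

Suppose $j$ is slow at $k$, and let $x_j$ be a point where $M_j(k)$ is attained. For $\varepsilon\le1/A$, combine (5.2), (2.3), and (5.3) on $B(0,2\cdot4^k)$. This gives
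$$\operatorname{osc}_{B(x_j,\varepsilon4^k)}w_{\Omega_j}\le C\varepsilon^{\beta/2}M_j(k+1)\le C\varepsilon^{\beta/2}b^2M_j(k),$$
where $C$ depends on neither $k$ nor the tract. Fix $\varepsilon$ with $C\varepsilon^{\beta/2}b^2<1$. Then $B(x_j,\varepsilon4^k)\subset\Omega_j$.

The points $x_j$ belonging to indices slow at $k$ are therefore $\varepsilon4^k$-separated in a disc of radius $4^k$. There are at most $9\varepsilon^{-2}$ of them. Averaging over $k$ gives $N\le18\varepsilon^{-2}$.

(4) We may assume $w=0$ on $I$. Fix a ball $B_0\supset I$ with cutoff $\zeta$. Testing (5.1) with $\zeta\max(-s,\min(w,s))$ gives the flux estimate
$$\int_{B_0\cap\{|w|<s\}}|\nabla w|^2d\mu\lesssim s\int|\nabla w||\nabla\zeta|\,d\mu\le Cs. \tag{5.4}$$

Let $x_0$ be an endpoint of $I$, and let $\varepsilon$ be small. Since $I$ is connected, it contains points $x_1,\dots,x_n$ with $\theta(x_0,x_j)=2j\varepsilon$ and $n\gtrsim1/\varepsilon$. Choose balls $B_j$ centred at $x_j$ with
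$$\delta(AB_j)<\varepsilon\lesssim\delta(B_j).$$
The balls $AB_j$ are disjoint and lie in $B_0\cap\{|w|<C\varepsilon\}$. By (5.4), one of them satisfies $\int_{AB_j}|\nabla w|^2d\mu\lesssim\varepsilon^2$. For this ball, (5.2) gives
$$\operatorname{osc}_{B_j}w\lesssim\mathcal R(B_j)^{1/2}\,\delta(B_j).$$
As $\varepsilon\to0$ the radius of $B_j$ tends to zero, so $\mathcal R(B_j)\to0$ by (2.3). ∎

**Corollary 5.2.** *A good function $h$ satisfies $\operatorname{osc}_Bh\asymp\operatorname{diam}_{\theta_h}B$ for all balls $B$. It is not constant on any nondegenerate segment in $X$.*

*Proof.* Take $u=h$ and $v=0$, so that $|\nabla h|=1$ a.e. Then (5.3) gives $\delta(B)\lesssim\operatorname{osc}_{2B}h$. The upper bound holds because $h$ is Lipschitz. The second assertion now follows from Lemma 5.1(4). ∎

## 6. Reflection: proof of Theorem 2.2

**Lemma 6.1.** *There is a good function $h$ with $h\circ\tau=h$.*

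*Proof.* Let $u$ be good. The difference $w=u-u\circ\tau$ vanishes on $\mathbb R$, and we may take its metric to be $\theta_u+\tau^*\theta_u$. A ball $B$ centred on $\mathbb R$ is $\tau$-invariant, so $\delta(B)\asymp\operatorname{osc}_Bu$.

By Lemma 5.1(4), for any prescribed $\varepsilon_n>0$ there are balls $B_n$ of radius at most $1$, centred on $[-1,1]$, with
$$\sup_{B_n}|w|\le\varepsilon_n\operatorname{osc}_{B_n}u.$$
Take $\psi_n$ from (M3) for $B_n$, and set $\phi_n=\psi_n\lambda^{-n}$. By Corollary 5.2 and (2.2),
$$\operatorname{osc}_{B(0,1)}(u\circ\phi_n)\ge c_n\operatorname{osc}_{B_n}u,$$
with $c_n>0$ independent of $B_n$.

Choose $\varepsilon_n=c_n/n$. Since $\phi_n$ commutes with $\tau$, every subsequential limit of $[u\circ\phi_n]$ is $\tau$-invariant. Lemma 4.2 provides a good limit. ∎

**Lemma 6.2.** *Suppose a difference $w$ is invariant under reflection in a coordinate axis $L$. Then every half-line in $L$ has a nondegenerate initial segment on which $w$ is monotone.*

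*Proof.* We first show that each tract $\Omega$, at level $t$ say, meets $L$ in an interval or not at all.

Let $x,y\in\Omega\cap L$, and join them by a path in $\Omega$. On this path $w\ge t'$ for some $t'>t$. Fold the path into one closed half-plane bounded by $L$. By symmetry, $w\ge t'$ on the folded path and on its mirror image. Together these form a loop. Each point of $L$ between $x$ and $y$ either lies on the loop or has winding number $\pm1$. By Lemma 5.1(1), $w\ge t'$ on $[x,y]$, so $[x,y]\subset\Omega$.

Call a component of a set $L\cap\{w>t\}$ a *hump*. We have shown that each hump is the intersection of $L$ with a tract. Since tracts are nested or disjoint, disjoint humps come from disjoint tracts. By Lemma 5.1(3), $w$ cannot have infinitely many disjoint humps. The same holds for $-w$.

If $w$ is not monotone on an open interval, then $w$ or $-w$ has a hump compactly contained in that interval. If this happened on every initial segment, one of $\pm w$ would have infinitely many disjoint humps. ∎

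### Tangents at crossing points

Fix $h$ as in Lemma 6.1. By Lemma 6.2 and Corollary 5.2, $h$ is strictly monotone on some open interval $I\subset[-1,1]$. Changing its sign if necessary, assume it is increasing there.

By (M3), infinitely many $a\in I$ have the form $a=\phi_a(0)$, where $\phi_a\in PSL_2(\mathbb R)$ is a local symmetry of $X$ on $\mathbb D$. For each such $a$, let $\mathcal T_a$ be the set of subsequential limits of $[h\circ\phi_a\circ\lambda^{-n}]$ as $n\to\infty$.

By Lemma 4.2, $\mathcal T_a$ is a nonempty compact set of good functions. They vanish at $0$, are $\tau$-invariant, and are nondecreasing on $\mathbb R$. The set is invariant under $Sg=[g\circ\lambda^{-1}]$.

Choose $g_0\in\mathcal T_a$. The function
$$g_0+g_0\circ\sigma=g_0-(-g_0\circ\sigma)$$
is a $\sigma$-invariant difference, and it equals $2g_0$ on the imaginary axis. By Lemma 6.2, $t\mapsto g_0(it)$ is monotone on some interval $[0,\varepsilon]$.

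Let $\mathcal M_a\subset\mathcal T_a$ be the set of subsequential limits of $S^ng_0$ as $n\to\infty$. It is nonempty, compact, and invariant under $S$ and $S^{-1}$. Its members are all monotone on $i[0,\infty)$ in the same direction. By Corollary 5.2, their monotonicity on this half-axis and on $\mathbb R$ is strict.

One of the two directions occurs for infinitely many $a$. Replacing $(h,I,\phi_a)$ by $(-h\circ\sigma,-I,\sigma\phi_a\sigma)$ replaces each tangent $g$ by $-g\circ\sigma$. This reverses the direction on $i[0,\infty)$ and preserves it on $\mathbb R$. So we may assume that there is an infinite set $\mathcal A\subset I$ with the following property:

$(*)$ *For $a\in\mathcal A$, every $g\in\mathcal M_a$ is strictly increasing on $\mathbb R$ and on $i[0,\infty)$.*

**Lemma 6.3.** *For each $a\in\mathcal A$, some $g\in\mathcal M_a$ takes a negative value in the open first quadrant.*

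*Proof.* Suppose not, and let $X_+=X\cap\{\operatorname{Re}z\ge0\}\setminus\{0\}$. This set is connected, because it is the image of $X\setminus\{0\}$ under folding.

By $\tau$-invariance and $(*)$, every $g\in\mathcal M_a$ is nonnegative on $X_+$ and positive on $i\mathbb R\setminus\{0\}$. A zero with positive real part would make $g$ vanish on a ball, by Lemma 5.1(2). This is impossible for a good function, so $g>0$ on $X_+$.

By compactness, the maximum
$$M=\max\Big\{\frac{-g(\sigma z)}{g(z)}:\ g\in\mathcal M_a,\ z\in X_+,\ 1\le|z|\le\lambda\Big\}$$
exists. Taking $z=1$ shows that $M>0$. By invariance of $\mathcal M_a$ under $S^{\pm1}$, the ratio is at most $M$ for all $z\in X_+$.

For a maximizing $g$, the difference $w=Mg+g\circ\sigma$ is nonnegative on $X_+$ and has a zero there. On $i\mathbb R\setminus\{0\}$ it equals $(M+1)g>0$. By Lemma 5.1(2), its zero set in $X_+$ is open. That set is also closed, nonempty and proper, contradicting connectedness. ∎

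The function $g$ in Lemma 6.3 has a saddle at the origin. We now transfer this to $h$.

**Lemma 6.4.** *Let $a\in\mathcal A$. There are arbitrarily small arcs $\Sigma\subset X$ through $a$, with endpoints $x\in I\cap(a,\infty)$ and $y$, and levels $t$ with*
$$h(a)<t<\min(h(x),h(y)),$$
*such that $x$ and $y$ lie in different components of $\{h>t\}$.*

*Proof.* Choose $g\in\mathcal M_a$ and $z\in X$ in the open first quadrant with $g(z)<0$.

By $(*)$ and compactness, the values of members of $\mathcal M_a$ at $1$ and $i$ are at least some $c_0>0$. Applying this to $S^{-k}g$ gives
$$\min\big(g(\lambda^k),g(i\lambda^k)\big)\ge c_0\operatorname{osc}_{B(0,\lambda^k)}g.$$
The right side tends to infinity by Corollary 5.2 and (2.2).

Put $\rho=2|z|$ and choose $T>\sup_{B(0,\rho)}g$; in particular $T>0$. Then choose $R>\rho$ with $g(R)>T$ and $g(iR)>T$. On $\Sigma_0=[iR,0]\cup[0,R]$ we have $g\ge0$.

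Since $g\in\mathcal T_a$, there are arbitrarily large $n$ for which $\phi=\phi_a\lambda^{-n}$ and $F=[h\circ\phi]$ satisfy
$$F<T\text{ on }B(0,\rho),\qquad F(R),F(iR)>T,\qquad F(z)<\min_{\Sigma_0}F.$$
Set $\Sigma=\phi(\Sigma_0)$, $x=\phi(R)$ and $y=\phi(iR)$. Let $t$ be the level of $h$ corresponding to the level $T$ of $F$. For large $n$, everything except the last assertion is clear.

Suppose a path $\gamma$ in $\{h>t\}$ joins $x$ to $y$. Since $h\circ\tau=h$, we may fold $\gamma$ into the closed upper half-plane. The path avoids the whole planar disc $\Delta=\phi(\mathbb D(0,\rho))$, because $h<t$ on $X\cap\Delta=\phi(B(0,\rho))$.

The loop formed by $\gamma$ and $\Sigma$ lies in the closed upper half-plane. So its winding number about $\phi(\bar z)$ is zero. The planar arc $\phi([z,\bar z])$ lies in $\Delta$ and crosses this loop exactly once, transversally, at $\phi(\operatorname{Re}z)$. Hence the winding number about $\phi(z)$ is $\pm1$.

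But $h(\phi(z))$ is smaller than the minimum of $h$ on the loop. This contradicts Lemma 5.1(1). ∎

### The contradiction

Take $a_1<\dots<a_N$ in $\mathcal A$ with $N>N(h)$, where $N(h)$ is the bound in Lemma 5.1(3). The values $h(a_j)$ are strictly increasing. Apply Lemma 6.4 at each $a_j$ to obtain $\Sigma_j,x_j,y_j,t_j$. Choose the arcs so small that, whenever $j<k$,
$$x_j<a_k\qquad\text{and}\qquad h>t_j\text{ on }\Sigma_k.$$
In particular $t_j<t_k$.

Let $\Omega_j$ be the component of $\{h>t_j\}$ containing $y_j$. It does not contain $x_j$. For $j<k$, the set
$$[x_j,a_k]\cup\Sigma_k\cup\Omega_k$$
is connected, lies in $\{h>t_j\}$, and contains $x_j$. It is therefore disjoint from $\Omega_j$.

Thus $\Omega_1,\dots,\Omega_N$ are pairwise disjoint tracts of $h$, contradicting $N>N(h)$. This proves Theorem 2.2. ∎

## 7. Proofs of Theorems A, B and C

A $Q$-regular Loewner space has conformal dimension $Q$ [Ty; He, Chapter 15]. Suppose $K$ is Ahlfors regular of dimension less than $2$ and is quasisymmetric to such a space. Then $1<Q<2$. Pulling back the metric and measure gives a gauge with $(p,\kappa)=(Q,0)$ that supports a $p$-Poincaré inequality. Theorem 2.2 therefore has the following consequence.

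**Corollary 7.1.** *An Ahlfors regular planar continuum of dimension less than $2$ with crossing mirrors is not quasisymmetric to a Loewner space.*

### Proof of Theorem A

A square carpet $K$ is Ahlfors regular of dimension less than $2$. It is locally connected, since it is a finite union of arbitrarily small connected cells.

Put $K^*=K\cup\sigma K\cup\tau K\cup\sigma\tau K$. By the midline symmetries, $K^*$ is a $2\times2$ block of translates of $K$. Also $\ell K^*\cap[-1,1]^2=K^*$.

Let $X=\bigcup_{n\ge0}\ell^nK^*$ and $\lambda=\ell$. Let $G$ be generated by $\sigma,\tau,\lambda$ and the translations by $\mathbb Z+i\mathbb Z$.

For (M1), only the connectedness of $X\setminus\{0\}$ needs comment. The punctured axes and the boundaries of the squares $[-\ell^k,\ell^k]^2$, $k\in\mathbb Z$, form a connected subset of $X\setminus\{0\}$. Every path in $X$ from a nonzero point to $0$ meets this subset before reaching $0$.

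For (M2), the disc $\mathbb D(x,r)$ contains a cell $b+\ell^{-n}K$ with $\ell^{-n}\asymp r$. Since boundary squares are always kept, the four level-two squares around the point $\ell^{-1}+i\ell^{-2}$ are all kept. So we may take
$$\phi(z)=b+\ell^{-n}\big(\ell^{-1}+i\ell^{-2}+\ell^{-2}z\big).$$

For (M3), every grid square touching $\mathbb R$ is kept. So we may take $\phi(z)=\ell^{-n}(j+z)$ for suitable integers $n,j$.

Thus $K$ has crossing mirrors, and Corollary 7.1 gives the first assertion.

For the standard carpet, every metric attaining the conformal dimension is Loewner; see [CE] and [MS]. Briefly, the carpet has the CLP with exponent equal to its conformal dimension $Q$, and the CLP is quasisymmetrically invariant [BoK1]. In a $Q$-regular metric, combinatorial and analytic $Q$-moduli are comparable [Ha, Appendix B], so the CLP gives the Loewner property. The second assertion follows. ∎

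### Proof of Theorem B

Let $d_f$ be the Hausdorff dimension of $K$ and $d_w$ the walk dimension of its Brownian motion. Then $\kappa=d_w-d_f>0$, since $d_w\ge2>d_f$.

Suppose $(\theta,\mu)$ gives $\mathrm{PHI}(2)$. By [KM, Theorem 4.5], $\mu$ is doubling and the time-changed Dirichlet form satisfies the Poincaré inequality with scale function $s^2$. Moreover, for some $C>1$ and all small $s$,
$$\operatorname{Cap}\big(B_\theta(x,s),K\setminus B_\theta(x,Cs)\big)\asymp\mu(B_\theta(x,s))/s^2.$$

These capacities are unchanged by the time change. Choose $r$ with $\delta(B(x,r))\asymp s$. By quasisymmetry, both $\theta$-balls lie between Euclidean balls of radius comparable to $r$, and the two plates are at Euclidean distance $\gtrsim r$. The Barlow–Bass estimates [BB99] then show that the same capacity is comparable to $r^{d_f-d_w}$. Hence (2.1) holds with $p=2$, and $(\theta,\mu)$ is a gauge.

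By [KM, Proposition 2.11], $\theta$ is bi-Lipschitz to the intrinsic metric of the time-changed form. By [KZ, Theorem 2.1], every $\theta$-Lipschitz $f$ therefore lies in the domain of the form and has energy measure at most $C(\operatorname{Lip}f)^2\mu$. So $(K,\theta,\mu)$ supports a $2$-Poincaré inequality in the sense of §1.

The group $G$ in the proof of Theorem A consists of similarities, so this contradicts Theorem 2.2. ∎

### Proof of Theorem C

**The group.** Define $t>0$ by $2(1-t^2)\cos^2(\pi/q)=1$. Since $q\ge7$, we have $1/3<t^2<1/2$. In the Klein ball model of $\mathbb H^3$ consider the chamber
$$0\le x_1\le x_2\le x_3\le t.$$
Its walls are $x_1=0$, $x_1=x_2$, $x_2=x_3$ and $x_3=t$. Consecutive walls meet at angles $\pi/4$, $\pi/3$ and $\pi/q$, and the other pairs are orthogonal. By Poincaré's polyhedron theorem, the reflections $s_1,\dots,s_4$ in these walls generate a discrete copy of $W_q$.

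Only the vertex $(t,t,t)$ lies outside the ball. Its polar plane $x_1+x_2+x_3=1/t$ is orthogonal to the last three walls and misses the first face. It truncates the chamber to a compact polyhedron. The translates of this polyhedron form a convex set bounded by planes at positive mutual distances.

Thus $W_q$ is convex cocompact, and hence hyperbolic. Its boundary is quasisymmetric to its limit set $\Lambda$. This limit set is a Sierpiński carpet whose complementary components are round discs with disjoint closures. It is Ahlfors regular [Su] and porous, so it has dimension less than $2$.

**The CLP.** Bourdon and Kleiner [BoK1, Theorem 1.1] prove the following criterion. A connected boundary of a hyperbolic Coxeter group, of conformal dimension greater than $1$, has the CLP if:

- its proper connected parabolic limit sets have strictly smaller conformal dimension;
- any two distinct such sets have empty or totally disconnected intersection.

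The only infinite proper special subgroup of $W_q$ is the triangle group $\langle s_2,s_3,s_4\rangle$. So the proper parabolic limit sets are the pairwise disjoint boundary circles of the complementary discs. These have conformal dimension $1$. The conformal dimension of $\Lambda$ exceeds $1$ by Mackay's theorem [Ma], since $\Lambda$ is a connected group boundary without local cut points. Hence $\Lambda$ has the CLP.

**Crossing mirrors.** The planes $\Pi_j=\{x_j=0\}$ and $\{x_j=\pm t\}$ are mirrors of $W_q$. The square $\Pi_1\cap[-t,t]^3$ is compact in $\mathbb H^3$, because $2t^2<1$. The four mirrors bounding it are orthogonal to $\Pi_1$, so their reflections generate a group acting cocompactly on $\Pi_1$. Hence $\partial\Pi_1\subset\Lambda$, and likewise $\partial\Pi_2\subset\Lambda$.

Choose a coordinate on the sphere in which these two orthogonal circles are the coordinate axes. The reflections in $\Pi_1$ and $\Pi_2$ become $\sigma$ and $\tau$. The product of the reflections in $x_3=\pm t$, taken in the appropriate order, becomes a dilation $\lambda>1$. So $X=\Lambda\setminus\{\infty\}$ satisfies (M1), because a carpet remains connected when two points are removed.

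Let $\psi$ be a Möbius map whose pole lies outside $\Lambda$. Put $K=\psi(\Lambda)$ and $G=\langle W_q,\psi\rangle$.

Let $H$ be either $W_q$ or the cocompact Fuchsian group $W_q\cap PSL_2(\mathbb R)$. We use the standard expansion property of convex cocompact groups [Su]. Every spherical disc of radius $r\le1$ centred on the limit set of $H$ contains a set $\gamma_1(\Delta)$, where $\gamma_1\in H$, the disc $\Delta$ has a fixed radius and is centred on that limit set, and the spherical derivative of $\gamma_1$ on $\Delta$ is comparable to $r$.

The $H$-orbit of $0$ is dense in the limit set of $H$, and $\lambda\in H$. By compactness, $\Delta$ therefore contains $\gamma_2(\mathbb D)$ for some $\gamma_2$ in a fixed finite subset of $H$. The maps $\psi\gamma_1\gamma_2$ for the first choice of $H$ give (M2). The maps $\gamma_1\gamma_2$ for the second give (M3).

By Corollary 7.1, the boundary of $W_q$ is not quasisymmetric to a Loewner space. Finally, an Ahlfors regular metric attaining a conformal dimension $Q>1$ on a hyperbolic group boundary is Loewner [BK, Theorem 1.3]. So the conformal dimension is not attained. ∎
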